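# Tight low-degree hardness for solving random polynomial equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Montanari and Subag proved that Lipschitz algorithms cannot solve a system of $\alpha d$ random polynomial equations on $\mathbb S^{d-1}$ to an energy below an explicit threshold $\mathsf{ALG}$. We prove that the same threshold binds every algorithm that is stable under noise of variance $\omega(1/d)$, including polynomials of degree $o(d)$. The degree range is optimal, since degree $O(d)$ reaches the true minimum. The main tool is a model-independent theorem that builds ultrametric trees of solutions from noise stability, without overlap concentration. It also gives tight degree-$o(d)$ hardness for mixed spherical spin glasses.

## 1. Introduction

### 1.1 Model and threshold

Let $\xi(q)=\sum_k\xi_kq^k$ be a nonconstant polynomial with nonnegative coefficients and, as in [1, §2], $\xi(0)>0$. Fix $\alpha>0$ and let $n=\lceil\alpha d\rceil$. Define

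$$F_i(x)=\sum_k\sqrt{\xi_k}\sum_{j_1,\dots,j_k\le d}G^{(k)}_{i,j_1,\dots,j_k}x_{j_1}\cdots x_{j_k}\quad(i\le n),\qquad H(x)=\tfrac12|F(x)|^2 .$$

The coefficient vector $G$ is standard Gaussian, with law $\gamma$. An *algorithm* is a Borel map $G\mapsto\mathcal A(G)\in\mathbb S^{d-1}$. Write $\mathbb B$ for the unit ball of $\mathbb R^d$, and

$$G_s=e^{-s}G+\sqrt{1-e^{-2s}}\,\tilde G,$$

where $\tilde G$ is an independent copy of $G$.

Put $\Xi=\xi\xi'$. Let $q_*$ be the unique nonnegative root of $q\,\Xi'(q)=\Xi(q)$, with $q_*=\infty$ if $\xi$ is affine. For $a,b\ge0$ set

$$V_0(q)=\Big(\sqrt{\xi(q)}-\sqrt{q\xi'(q)/\alpha}\Big)_+^2,\qquad \Phi(a,b)=\sup_{\sigma>0}\Big\{\frac a{1+\sigma a}-\sigma b-\frac1{\alpha\sigma}\Big\}.$$

Define a continuous function $V$ on $[0,1]$ and the threshold by

$$V=V_0\ \text{ for }q\le q_*,\qquad V'=\Phi(\xi',V\xi'')\ \text{ for }q>q_*,\qquad \mathsf{ALG}=\tfrac12V(1).$$

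The function $\Phi$ is continuous, $1$-Lipschitz in $a$ and nonincreasing in $b$, and $\Phi(a,0)=a(1-\alpha^{-1/2})_+^2\ge 0$. Hence the equation has a unique nonnegative solution. Our $\mathsf{ALG}$ is the constant $u_{\rm alg}(\alpha,\xi)$ of [1, §2], which equals their $\mathsf{ALG}$ by [1, Theorem 2].

### 1.2 Best previous results

Montanari and Subag [2] gave an efficient algorithm achieving $H/n\le\mathsf{ALG}+\varepsilon$. For $\alpha\le1$, their main theorem in [1] says that an $O(d^{-1/2})$-Lipschitz algorithm achieves $H/n\le\mathsf{ALG}-\varepsilon$ only with exponentially small probability.

Their proof uses the branching overlap gap property (OGP) of Huang and Sellke [3, 4], and applies more generally when the overlaps $\langle\mathcal A(G),\mathcal A(G_s)\rangle$ concentrate. Concentration can fail even for normalized polynomials of degree one. The exact perceptron thresholds of Huang, Sellke and Sun [7] are also for Lipschitz algorithms.

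For spin glasses, two kinds of low-degree bounds were known.

- Building on [8], Huang and Sellke [5] ruled out degree $o(d)$ for pure even $p$-spin models, but only at energies near the optimum. They posed the problem of deducing such hardness from the branching OGP.
- Sellke [6] reached the exact threshold, but only for constant degree and pure spherical models.

### 1.3 New results

**Theorem 1.** For every $\alpha,\varepsilon>0$ there are $\delta,s_0,c,C>0$, depending only on $(\xi,\alpha,\varepsilon)$, such that for every $d$, every algorithm $\mathcal A$ and every $s\in(0,s_0]$,

$$\mathbb P\Big(H(\mathcal A(G))\le n(\mathsf{ALG}-\varepsilon),\ \ |\mathcal A(G)-\mathcal A(G_s)|\le\delta\Big)\le Ce^{-csd}.$$

Nothing beyond measurability is assumed of $\mathcal A$. Randomized algorithms are covered by conditioning on the seed. Say that $\mathcal A$ *succeeds* if $H(\mathcal A(G))\le n(\mathsf{ALG}-\varepsilon)$.

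**Corollary 2.** Let $\mathcal P\not\equiv0$ be an $\mathbb R^d$-valued polynomial in $G$ of degree at most $D$, where $D\ge1$.

(a) Suppose $\mathbb E|\mathcal P|^2\le1$. Let $b\in(0,1]$ and $x=D/(b^2d)$. Then
$$\mathbb P\big(|\mathcal P|\ge b\text{ and }\mathcal P/|\mathcal P|\text{ succeeds}\big)\le Cx\log(2+1/x).$$
For fixed $b$, this tends to $0$ whenever $D=o(d)$.

(b) If $D=o(\sqrt d)$, then $\mathcal P/|\mathcal P|$ succeeds with probability $o(1)$, with no assumption on $|\mathcal P|$.

(c) An $L$-Lipschitz algorithm succeeds with probability at most $C\exp(-c\min\{d,L^{-2}\})$.

Part (c) shows that Theorem 1 contains the main theorem of [1], now for all $\alpha>0$. Parts (a) and (b) extend it to low-degree polynomials. We do not claim to subsume [1, Theorem 3], since overlap concentration and noise stability are incomparable assumptions.

**Theorem 3.** For every $\varepsilon>0$ there is $C$ such that, for large $d$, some polynomial $\mathcal P$ of degree at most $Cd$ with $\mathbb E|\mathcal P|^2\le1$ satisfies

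$$\mathbb P\Big(|\mathcal P|\ge\tfrac12,\ \ H(\mathcal P/|\mathcal P|)\le\min_{\mathbb S^{d-1}}H+\varepsilon n\Big)\ge1-\varepsilon .$$

By [2], there are $(\xi,\alpha)$ for which exact solutions exist with high probability while $\mathsf{ALG}>0$. For these, the degree needed to beat $\mathsf{ALG}$ in the sense of Corollary 2(a) is exactly of order $d$.

For the spherical spin glass $F_1$, put $\hat q=\max\{q\in[0,1]:\xi'(q)\ge q\xi''(q)\}$. Its algorithmic threshold [3, 4] is

$$\mathsf{ALG}_{\rm sp}=\sqrt{\hat q\,\xi'(\hat q)}+\int_{\hat q}^1\sqrt{\xi''(q)}\,dq .$$

**Theorem 4.** Theorem 1 and Corollary 2 also hold when success means $F_1(\mathcal A(G))\ge\sqrt d\,(\mathsf{ALG}_{\rm sp}+\varepsilon)$. Here $\xi(0)=0$ is allowed.

This solves the problem posed in [5] for mixed spherical models.

The proofs use only standard Gaussian tools: concentration, the Poincaré inequality, hypercontractivity and comparison inequalities. Section 2 contains the main new argument.

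## 2. Trees from noise stability

In this section $\gamma$ is a standard Gaussian measure in any finite dimension, and $\|\cdot\|$ is the $L^2(\gamma)$ norm. Let $P_s(g,\cdot)$ be the law of $G_s$ given $G=g$. These kernels form a self-adjoint Markov semigroup. All sets and functions are Borel.

Consider the $k$-ary tree of depth $\tau$. Write $|v|$ for the depth of $v$, $v^-$ for its parent, and $u\wedge v$ for the last common ancestor. The *Gaussian tree* with correlations $\rho_1,\dots,\rho_\tau$ has $G^{\rm root}\sim\gamma$ and

$$G^v=\rho_{|v|}G^{v^-}+\sqrt{1-\rho_{|v|}^2}\,Z^v,$$

with independent $Z^v\sim\gamma$.

**Theorem 5.** For all integers $N,k\ge1$ and $\lambda\in(0,1)$ there are dimension-free $\delta,C>0$ with the following property. Let $\mathcal A$ be an algorithm, $\Sigma$ a set of inputs and $s\in(0,1]$. Suppose

$$p:=\mathbb P\big(G\in\Sigma,\ G_s\in\Sigma,\ |\mathcal A(G)-\mathcal A(G_s)|\le\delta\big)>0 .$$

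Then there are $1\le\tau\le N$, numbers $0\le q_0\le\dots\le q_\tau=1$ with gaps at most $1/N$, and $\rho_1,\dots,\rho_\tau\in(0,1]$, such that:

1. either $q_0=0$ or $\rho_1\le\lambda$;
2. with probability at least $(p/2)^{C/s}$, the Gaussian tree admits points $m_v\in\mathbb B$ such that $G^v\in\Sigma$ and $m_v=\mathcal A(G^v)$ at every leaf, and
$$|\langle m_u,m_v\rangle-q_{|u\wedge v|}|\le\lambda\quad\text{for all vertices }u,v.\tag{1}$$

As in [5], we follow a noise chain and pay a bounded cost per step to keep it successful and stable. The new idea is to optimize over reweightings of the chain that keep the mean output long, and to stop when one more step becomes expensive. At that moment the output must have small covariance, and its mean is again a stable algorithm on a smaller sphere. We can therefore iterate.

### 2.1 Two lemmas

Call a set $\Omega$ with $\gamma(\Omega)>0$, together with a map $m:\Omega\to\mathbb B$, **$(s,\delta,c)$-mobile** if

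$$P_s\big(g,\{g'\in\Omega:|m(g')-m(g)|\le\delta\}\big)\ge c\quad\text{for every }g\in\Omega .$$

Hypercontractivity gives $c\gamma(\Omega)\le\langle1_\Omega,P_s1_\Omega\rangle\le\gamma(\Omega)^{2/(1+e^{-s})}$. Therefore

$$\gamma(\Omega)\ge c^{1+2/s}.\tag{2}$$

**Lemma 6.** Let $W$ be a symmetric set of pairs, and let $f\ge0$ with $0<\|f\|<\infty$. Suppose $\mathbb E[f(G)f(G_s)1_W(G,G_s)]\ge b\|f\|^2$ for some $b>0$. Then there is $\Omega$ with $\gamma(\Omega)>0$ such that

$$P_s\big(g,\{g'\in\Omega:(g,g')\in W\}\big)\ge b^2/5\quad\text{for every }g\in\Omega.$$

*Proof.* We peel off points of small degree, as for cores of graphs. Let $c=b^2/5$ and let $W_g$ be the section of $W$ at $g$. Starting from the whole space $\Omega_0$, put

$$\Omega_{i+1}=\{g\in\Omega_i:P_s(g,W_g\cap\Omega_i)\ge c\}.$$

The set $\Omega=\bigcap_i\Omega_i$ satisfies the required inequality, by continuity of measure.

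Let $W'$ consist of the pairs $(g,g')\in W$ with $g\in\Omega_i\setminus\Omega_{i+1}$ and $g'\in\Omega_i$ for some $i$. Then $P_s(g,W'_g)\le c$ for all $g$. If $\gamma(\Omega)=0$, almost every pair of $W$ lies in $W'$ or in its transpose. Cauchy–Schwarz then gives

$$b\|f\|^2\le2\,\mathbb E[f(G)f(G_s)1_{W'}]\le2\sqrt c\,\|f\|^2<b\|f\|^2,$$

a contradiction. ∎

Next, define a random weight on $\mathbb R^d$ by

$$\psi(x)=\tfrac12\big(1+\cos(\langle Z,x\rangle+U)\big)\in[0,1],$$

where $Z\sim N(0,I_d)$ and $U$ is independent and uniform on $[0,2\pi]$.

**Lemma 7.** Let $\eta\in(0,1)$ and $\kappa=\eta^2/2700$. Let $\mu$ be a probability measure on $\mathbb B$ with mean $b$, where $|b|\ge r\ge0$. If $|b|>r+\eta$ or $\|\operatorname{Cov}\mu\|_{\rm op}>\eta$, then

$$\mathbb E_\psi\Big(\Big|\int x\psi\,d\mu\Big|-(r+\kappa)\int\psi\,d\mu\Big)_+\ge\kappa .$$

*Proof.* Put $h=\int\psi\,d\mu$ and $w=\int(x-b)\cos(\langle Z,x\rangle+U)\,d\mu$. The reweighted measure has mean $b_\psi=b+w/(2h)$. Since $\mathbb E[2h]=1$, $\mathbb Ew=0$ and $h\le1$,

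$$\mathbb E[2h|b_\psi|^2]\ge|b|^2+\tfrac12\mathbb E|w|^2.$$

For a unit vector $u$, let $X=-\langle Z,u\rangle\sin(\langle Z,b\rangle+U)$. Averaging over $U$ and then over $Z$ gives

$$\mathbb E[X\langle w,u\rangle]=\tfrac12\int\langle x-b,u\rangle^2e^{-|x-b|^2/2}\,d\mu\ge\tfrac1{15}\langle u,(\operatorname{Cov}\mu) u\rangle .$$

As $\mathbb EX^2\le1$, we get $\mathbb E|w|^2\ge\|\operatorname{Cov}\mu\|_{\rm op}^2/225$. Under either hypothesis, therefore,

$$\mathbb E[2h(|b_\psi|^2-r^2)]\ge\eta^2/450=6\kappa.$$

Finally, $(|b_\psi|-r-\kappa)_+\ge\frac12(|b_\psi|^2-r^2)-\kappa$. Hence $\mathbb E[2h(|b_\psi|-r-\kappa)_+]\ge2\kappa$, which is the claim. ∎

### 2.2 Building one level

**Proposition 8.** Let $\eta,\kappa$ be as in Lemma 7, let $r\ge0$, and let $J\ge2$ be an integer. Suppose $(\Omega,m)$ is $(s,\kappa/2,c)$-mobile and $|m|\ge r+\kappa$ on $\Omega$. Put

$$\theta=\kappa c^2/8,\qquad \omega=\theta^{J+1+1/\kappa}\gamma(\Omega)^{1/2}.$$

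Then there are an integer $0\le j\le J$, a number $r'\ge r$, a set $\Omega'$ and a probability kernel $\nu$ from $\Omega'$ to $\Omega$ with the following properties. Writing $m'(g)=\int m\,d\nu_g$, every $g\in\Omega'$ satisfies

$$\nu_g\le\omega^{-1}P_{js}(g,\cdot),\qquad\|\operatorname{Cov}_{\nu_g}m\|_{\rm op}\le\eta,\qquad r'\le|m'(g)|\le r'+\eta .\tag{3}$$

Moreover, one of the following holds:

- (a) $r'=r$, and $(\Omega',m')$ is $(2s,4\sqrt\eta,\theta^4/1280)$-mobile;
- (b) $j=J$, and $\gamma(\Omega')\ge\omega^2$.

*Proof.* Extend $m$ by zero outside $\Omega$. Let $\mathcal K_j$ be the class of kernels $K=Q_1\cdots Q_j\phi$. Here $Q_i(g,dg')=w_i(g,g')P_s(g,dg')$ with $0\le w_i\le1$, and $\phi$ is multiplication by a function with $0\le\phi\le1_\Omega$. In particular $K\le P_{js}$. For $x\ge0$ define

$$f_{K,x}=\big(|Km|-xK1\big)_+,\qquad a(j,x)=\sup_{K\in\mathcal K_j}\|f_{K,x}\| .$$

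Note that $f_{K,x}\le K1\le1$, and that $a(j,x)=0$ for $x\ge1$. Where $K1(g)>0$, put $\nu_g^K=K(g,\cdot)/K1(g)$ and $b_K(g)=\int m\,d\nu_g^K$.

*Step 1: extending the chain.* For $g\in\Omega$, let $Q(g,\cdot)$ be the restriction of $P_s(g,\cdot)$ to $\{g'\in\Omega:|m(g')-m(g)|\le\kappa/2\}$, rescaled to have mass $c$. Put $Q(g,\cdot)=0$ for $g\notin\Omega$. Mobility gives $Q\le P_s$.

If $K\in\mathcal K_j$, then $KQ\in\mathcal K_{j+1}$. Also $KQ1=cK1$ and $|KQm-cKm|\le(c\kappa/2)K1$. Hence

$$a(j+1,x)\ge c\,a(j,x+\kappa/2).\tag{4}$$

*Step 2: reweighting the endpoint.* Call $g$ *bad* for $(K,x)$ if $f_{K,x}(g)>0$ and either $|b_K(g)|>x+\eta$ or $\|\operatorname{Cov}_{\nu^K_g}m\|_{\rm op}>\eta$.

Let $K_\psi\in\mathcal K_j$ be obtained from $K$ by replacing $\phi$ with $\phi\cdot(\psi\circ m)$. For bad $g$, Lemma 7 gives

$$\mathbb E_\psi f_{K_\psi,x+\kappa}(g)\ge\kappa K1(g)\ge\kappa f_{K,x}(g).$$

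The law of $\psi$ does not depend on $g$. Minkowski's inequality therefore yields

$$\|f_{K,x}1_{\rm bad}\|\le\kappa^{-1}a(j,x+\kappa).\tag{5}$$

*Step 3: choosing the time.* Write $a_j=a(j,r)$. Since $|m|\ge r+\kappa$ on $\Omega$, we have $a_0\ge\kappa\gamma(\Omega)^{1/2}$ and $a(0,r+\kappa/2)\ge a_0/2$. By (4), $a_1\ge\theta a_0$.

**Case (a): $a_{j+2}<\theta a_{j+1}$ for some $0\le j\le J-2$.** Take the least such $j$. Then $a_{j+1}\ge\theta a_j$ and $a_{j+1}\ge\theta^Ja_0\ge8\omega$.

Choose $K^+\in\mathcal K_{j+1}$ with $\|f_{K^+,r}\|\ge a_{j+1}/2$. Write $K^+=Q_1K$ with $K\in\mathcal K_j$, and put $f=f_{K,r}$. By (5), and by (4) applied twice,

$$\|f1_{\rm bad}\|\le\kappa^{-1}c^{-2}a_{j+2}\le a_{j+1}/8 .$$

Let $S$ be the set of $g$ that are not bad for $(K,r)$ and have $f(g)\ge\omega$. Then $\|f1_{S^c}\|\le a_{j+1}/4$, and (3) holds on $S$ with $\nu=\nu^K$ and $r'=r$.

It remains to find a mobile subset of $S$. Let $u(g)$ be the unit vector in the direction of $K^+m(g)$, or a fixed unit vector if $K^+m(g)=0$. Define

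$$T(g,dg')=1\{g'\in S,\ \langle b_K(g'),u(g)\rangle\ge r\}\,P_s(g,dg').$$

Then

$$f_{K^+,r}(g)\le\int\big(\langle Km(g'),u(g)\rangle-rK1(g')\big)_+P_s(g,dg')\le Tf(g)+P_s(f1_{S^c})(g).$$

Consequently $\|Tf\|\ge a_{j+1}/4\ge\theta\|f\|/4$. In particular $\|f\|>0$.

Every $g'$ allowed by the indicator in $T(g,\cdot)$ satisfies

$$|b_K(g')-ru(g)|^2\le(r+\eta)^2-r^2\le3\eta.$$

So any two such points form a pair in

$$W=\{(g',g'')\in S^2:|b_K(g')-b_K(g'')|\le4\sqrt\eta\}.$$

Two conditionally independent $P_s$-steps from $g\sim\gamma$ have the joint law of $(G,G_{2s})$. Thus

$$\mathbb E[f(G)f(G_{2s})1_W]\ge\|Tf\|^2\ge\tfrac{\theta^2}{16}\|f\|^2 .$$

Lemma 6 now gives a set $\Omega'\subseteq S$ satisfying (a).

**Case (b): there is no such $j$.** Then $a_J\ge\theta^Ja_0$. Let $i\ge0$ be the least integer with $a(J,r+(i+1)\kappa)<\theta\,a(J,r+i\kappa)$. It exists, and $i\le1/\kappa$, because $a(J,x)=0$ for $x\ge1$. Put $r'=r+i\kappa$ and $a=a(J,r')$, so that $a\ge8\omega$.

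Choose $K\in\mathcal K_J$ such that $f=f_{K,r'}$ has $\|f\|\ge a/2$. By (5), $\|f1_{\rm bad}\|\le a/8$. Let $\Omega'$ be the set of $g$ that are not bad for $(K,r')$ and have $f(g)\ge\omega$. Then (3) holds with $\nu=\nu^K$, and

$$\gamma(\Omega')^{1/2}\ge\|f1_{\Omega'}\|\ge a/4\ge\omega.\qquad∎$$

### 2.3 Proof of Theorem 5

Let $r_i=\sqrt{1-i/N}$, so that $r_{i-1}-r_i\ge1/(2N)$. Put

$$\eta=\eta_N=\frac{\lambda^2}{32N^2(k+1)^{2N}}.$$

Writing $\kappa_i=\eta_i^2/2700$, choose $\eta_{N-1},\dots,\eta_1$ successively so that $4\sqrt{\eta_i}\le\kappa_{i+1}/2$. Set $\delta=\kappa_1/2$ and $J=2+\lceil s^{-1}\log(1/\lambda)\rceil$.

Lemma 6 with $f=1$ gives $\Omega_0\subseteq\Sigma$ such that $(\Omega_0,m^{(0)}=\mathcal A)$ is $(s,\delta,p^2/5)$-mobile. At stage $i\ge1$, apply Proposition 8 to $(\Omega_{i-1},m^{(i-1)})$ with parameters $\eta_i,r_i,J$ and step $2^{i-1}s$. This produces $\Omega_i$, $m^{(i)}$, $\nu^{(i)}$ and $j_i$. Stop at the first stage $\tau$ at which (b) occurs, or at $\tau=N$.

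There are at most $N$ stages, so all mobility constants are at least $(p/2)^C$. By (2) and the choice of $J$, all the numbers $\gamma(\Omega_i)$ and $\omega$ that arise are at least $(p/2)^{C/s}$, after increasing $C=C(N,k,\lambda)$.

Let depth $\ell$ correspond to stage $\tau-\ell$. Put $q_\ell=r_{\tau-\ell}^2$ for $\ell\ge1$, and $q_0=\min\{r',r_{\tau-1}\}^2$, where $r'$ comes from the last stage. Put $\rho_{\tau-i+1}=\exp(-2^{i-1}sj_i)$. If the last stage is of type (b), then $\rho_1\le\lambda$. Otherwise $\tau=N$ and $q_0=0$.

Define a tilted law $\mathbb Q$ on the tree. The root has law $\gamma(\cdot\mid\Omega_\tau)$. The children of a stage-$i$ vertex $v$ are sampled independently from $\nu^{(i)}_{G^v}$. By (3), the density of $\mathbb Q$ with respect to the Gaussian tree is at most $(2/p)^{C/s}$, for a larger $C$. It therefore suffices to prove that the required event has $\mathbb Q$-probability at least $1/2$.

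For a stage-$i$ vertex put $m_v=m^{(i)}(G^v)$. The conditions at the leaves hold surely. We also have

$$\sqrt{q_{|v|}}\le|m_v|\le\sqrt{q_{|v|}}+\eta .$$

At the root, this uses that $m^{(\tau)}$ is an average of vectors of norm at most $r_{\tau-1}+\eta$.

Put $D_x=m_x-m_{x^-}$. Given all variables outside the subtree rooted at $x$, the vector $D_x$ is centered with covariance at most $\eta I$. Hence $\mathbb E_{\mathbb Q}\langle D_x,m_w\rangle^2\le\eta$ for every $w$ outside that subtree. For $a=u\wedge v$,

$$\langle m_u,m_v\rangle-|m_a|^2=\sum_{x\in(a,u]}\langle D_x,m_v\rangle+\sum_{x\in(a,v]}\langle D_x,m_a\rangle ,$$

so this difference has second moment at most $4N^2\eta$. There are at most $(k+1)^{2N}$ pairs $(u,v)$. By Chebyshev's inequality, all the differences are at most $\lambda/2$ in absolute value with probability at least $1/2$. Since $3\eta\le\lambda/2$, this implies (1). ∎

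## 3. Energy along one branching

Theorem 5 gives no regularity of the correlations, whereas the one-step estimate of [1] assumes a concave profile with bounded second derivative. We prove a bound for arbitrary correlations and step sizes.

Write $Y^G(x)=|F(x)|^2/n$. Call $F$ *regular* if $|F(x)|$ and $\|DF(x)\|_{\rm op}$ are at most $C_0\sqrt n$ on $\mathbb B$. By the standard net bound for injective norms of Gaussian tensors, a suitable $C_0(\xi,\alpha)$ makes $F$ regular with probability at least $1-e^{-d}$.

For $0\le q\le q'\le1$, $t\in[0,1]$ and $\sigma>0$, define

$$\mathcal R_\sigma(y)=\frac{y}{1+\sigma(\xi'(q')-t\xi'(q))}+\frac{\xi(q')-t\xi(q)}{1+\sigma\xi'(q')}-\frac{q'-q}{\alpha\sigma}.$$

This function is nondecreasing and $1$-Lipschitz in $y$.

**Lemma 9.** For every $\eta>0$ there are an integer $k$ and $\lambda,c,C>0$ such that, for all $q,q',t$ as above, the following hold with probability at least $1-Ce^{-cd}$.

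(i) Every $x\in\mathbb B$ with $\big||x|^2-q\big|\le\lambda$ has $Y^G(x)\ge V_0(q)-\eta$.

(ii) Let $G^i=\sqrt t\,G+\sqrt{1-t}\,Z^i$ for $i\le k$, with independent $Z^i\sim\gamma$. Consider any $m,m_1,\dots,m_k\in\mathbb B$ such that each $|m_i|^2$ is within $\lambda$ of $q'$, and all other entries of their Gram matrix are within $\lambda$ of $q$. Then

$$\max_iY^{G^i}(m_i)\ge\sup_{\sigma>0}\mathcal R_\sigma\big(tY^G(m)\big)-\eta .$$

The bound in (i) appears in [2]. Uniformity over $m$ in (ii) comes from Subag's multi-replica concentration idea [9], as in [1, 4].

*Proof.* We may assume $d$ is large. Let $F^i$ be the system with coefficients $G^i$. Put

$$h=q'-q,\qquad a=t\xi'(q),\qquad\beta(x)=\xi(q+x)-t\xi(q),\qquad\zeta(x)=\beta(x)-ax .$$

Both $\beta$ and $\zeta$ have nonnegative coefficients.

Fix $m$ with $|m|^2=q$. Condition on $f=F(m)$ and put $\hat f=f/|f|$. For $v\perp m$ with $|v|^2=h$, define

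$$R_i(v)=F^i(m+v)-\sqrt t\,f-\sqrt t\,\langle\hat f,DF(m)v\rangle\hat f .$$

The process $(F(m+v)-F(m))_{v\perp m}$ is independent of $f$. So the $R_i$ are conditionally centered Gaussian. With $x=\langle v,v'\rangle$, their covariances are

$$\mathbb E\,R_i(v)R_j(v')^{\mathsf T}=\begin{cases}\beta(x)I-ax\hat f\hat f^{\mathsf T},&i=j,\\ t(\xi(q+x)-\xi(q))I-ax\hat f\hat f^{\mathsf T},&i\ne j.\end{cases}\tag{6}$$

*Expectation.* We use Gordon's inequality [10]. Suppose that centered Gaussian processes $X_{v,w}$ and $X'_{v,w}$ have equal covariances when $v=v'$, and that $X$ has the larger covariances when $v\ne v'$. Then $\mathbb E\min_v\max_wX\ge\mathbb E\min_v\max_wX'$.

Fix $\varphi\in[0,\pi/2]$ and let

$$L_\varphi=\zeta'(h)\cos^2\varphi+\beta'(h)\sin^2\varphi=\xi'(q')-a\cos^2\varphi.$$

For unit vectors $w\perp\hat f$, set

$$X_{v,w}=\langle\hat f\cos\varphi+w\sin\varphi,R_1(v)\rangle+\sqrt{hL_\varphi}\,z,$$

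$$X'_{v,w}=\sqrt{\beta(h)}\sin\varphi\,\langle g,w\rangle+\sqrt{L_\varphi}\,\langle g',v\rangle+\sqrt{\zeta(h)}\cos\varphi\;z .$$

Here $z\in\mathbb R$, $g\in\mathbb R^n$ and $g'\in\mathbb R^d$ are independent standard Gaussians. The covariance of $X$ minus that of $X'$ is

$$L_\varphi(h-x)-(\zeta(h)-\zeta(x))\cos^2\varphi-\langle w,w'\rangle(\beta(h)-\beta(x))\sin^2\varphi .$$

It vanishes when $v=v'$. It is always nonnegative, since $|\beta'|\le\beta'(h)$ and $|\zeta'|\le\zeta'(h)$ on $[-h,h]$. Define the $1$-Lipschitz function

$$\Theta(y)=\max_{\varphi\in[0,\pi/2]}\Big\{y\cos\varphi+\sqrt{\beta(h)}\sin\varphi-\sqrt{hL_\varphi/\alpha}\Big\}.$$

Gordon's inequality, together with $d\le n/\alpha$, gives

$$\mathbb E\big[\min_v|\sqrt t f+R_1(v)|\ \big|\ f\big]\ge\sqrt n\,\Theta\Big(\sqrt{tY^G(m)}\Big)-2\sqrt{\xi(1)} .\tag{7}$$

*Concentration.* Let $\Psi_m$ be the minimum of $k^{-1}\sum_i|\sqrt tf+R_i(v_i)|$ over pairwise orthogonal $v_1,\dots,v_k$ as above. Its conditional mean is at least the right side of (7).

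For each such tuple, (6) shows that $(R_i(v_i))_{i\le k}$ has covariance at most $\xi(1)I$. Thus $\Psi_m$ is a $\sqrt{\xi(1)/k}$-Lipschitz function of a standard Gaussian vector. For fixed $\iota\in(0,1)$ and large $d$,

$$\mathbb P\Big(\Psi_m/\sqrt n<\Theta\big(\sqrt{tY^G(m)}\big)-2\iota\Big)\le e^{-k\iota^2n/(2\xi(1))}.\tag{8}$$

Apply this with $k=1$ and with $(t,q,q')$ replaced by $(0,0,q)$. Taking $\varphi=\pi/2$ and using regularity proves (i).

*Uniformity.* Take a $\iota$-net of $\mathbb S^{d-1}$ of size at most $(3/\iota)^d$, and scale it by $\sqrt q$. Choose $k\ge\iota^{-2}$ so large that the union of the events in (8) over the net has probability at most $e^{-d}$. Work outside this union, and assume that $F,F^1,\dots,F^k$ are regular.

Take $\lambda\le\iota^2/(k+1)$. Let $\Gamma$ be the Gram matrix of a configuration in (ii), and let $\Gamma_0$ be the exact target Gram matrix. The configuration consists of the columns of $O\Gamma^{1/2}$ for some isometry $O$. Since

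$$\|\Gamma^{1/2}-\Gamma_0^{1/2}\|_{\rm op}\le\|\Gamma-\Gamma_0\|_{\rm op}^{1/2}\le\iota,$$

the columns of $O\Gamma_0^{1/2}$ form an exact configuration within distance $\iota$. A rotation within $\iota$ of the identity moves its first point into the net. We obtain points $\bar m,\bar m+v_1,\dots,\bar m+v_k$ within $2\iota$ of the original ones, with $(v_i)$ admissible for $\Psi_{\bar m}$.

By orthogonality, $k^{-1}\sum_i|\langle\hat f,DF(\bar m)v_i\rangle|\le C_0\sqrt{n/k}$. Hence, for some $C'=C'(\xi,\alpha)$,

$$y':=\max_i\sqrt{Y^{G^i}(m_i)}+C'\iota\ \ge\ \Theta(y),\qquad y:=\sqrt{tY^G(m)}.$$

For every $\varphi$ and $\sigma>0$, Cauchy–Schwarz gives

$$\big(y\cos\varphi+\sqrt{\beta(h)}\sin\varphi\big)^2\le\Big(y'^2+\frac h{\alpha\sigma}\Big)(1+\sigma L_\varphi).$$

Divide by $1+\sigma L_\varphi=(1+\sigma\zeta'(h))\cos^2\varphi+(1+\sigma\beta'(h))\sin^2\varphi$ and maximize over $\varphi$. This gives

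$$y'^2+\frac h{\alpha\sigma}\ge\frac{y^2}{1+\sigma\zeta'(h)}+\frac{\beta(h)}{1+\sigma\beta'(h)},$$

that is, $y'^2\ge\mathcal R_\sigma(y^2)$. Since $Y^{G^i}\le C_0^2$, taking $\iota$ small proves (ii). ∎

## 4. No choice of correlations beats $V$

**Lemma 10.** Suppose $q_*<1$ and $V(1)>0$, and fix $q_-\in(q_*,1)$. There is $C_1$ such that for all $q_-\le q\le q'\le1$ and $t\in[0,1]$,

$$\sup_{\sigma>0}\mathcal R_\sigma(tV(q))\ge V(q')-C_1(q'-q)^2 .$$

*Proof.* First, $V>0$ on $[q_*,1]$. For $\alpha\le1$ this holds because $0$ is absorbing for the differential equation. For $\alpha>1$, we have $V(q_*)>0$ because $q_*\xi'(q_*)\le\xi(q_*)$, and a first zero of $V$ would have $V'>0$, which is impossible. Also $V<\xi$ on $(q_*,1]$, since $\Phi(a,b)<a$ for $a>0$.

On $(q_*,1]$ both $\xi'$ and $\xi''$ are positive. Substituting $\sigma=z/\xi'$ in $\Phi$ gives

$$V'=\frac{\xi'}{1+z}-\frac{zV\xi''}{\xi'}-\frac{\xi'}{\alpha z},\tag{9}$$

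where the maximizer $z=z(q)>0$ is the unique solution of

$$\frac{\xi'}\alpha=\frac{V\xi''}{\xi'}z^2+\frac{\xi'z^2}{(1+z)^2}.\tag{10}$$

The right side of (10) has positive derivative in $z$, so $z$ and $V$ are smooth on $[q_-,1]$. We claim that

$$V(1+z)^2\le\xi\quad\text{on }(q_*,1].\tag{11}$$

Put $\Delta=\sqrt\xi-\sqrt V>0$ and $z_0=\Delta/\sqrt V$. The claim says $z\le z_0$. At $z_0$ the right side of (10) equals $\Delta^2\Xi'/\Xi$. So (11) is equivalent to

$$\chi:=\frac{\alpha\Delta^2}{\xi'}-\frac{\Xi}{\Xi'}\ge0 .$$

At a zero of $\chi$ we have $z=z_0$, and (9) gives

$$\Delta'=\frac{\Delta\xi''}{2\xi'}+\frac{\xi'}{2\alpha\Delta}.$$

Hence $(\alpha\Delta^2/\xi')'=1$ there. (A related identity appears in [1, Appendix C].) It follows that $\chi'=\Xi\,\Xi''/\Xi'^2>0$ at every zero of $\chi$. If $q_*>0$, these formulas also hold at $q_*$, where $\chi(q_*)=q_*-q_*=0$. Thus $\chi\ge0$.

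If $q_*=0$, replace $\xi$ by $\xi+\nu q$ with $\nu>0$. The new root $q_*^\nu$ is positive and tends to $0$ with $\nu$, and $V^\nu(q_*^\nu)\to\xi(0)=V(0)$. The monotonicity and Lipschitz properties of $\Phi$ give $|V^\nu-V|'\le\nu$ almost everywhere on $[q^\nu_*,1]$. So $V^\nu\to V$ on $(0,1]$, and $\chi\ge0$ passes to the limit. This proves (11).

Now take $h=q'-q$, $z=z(q)$ and $\sigma=z/\xi'(q')$. Functions without an argument are evaluated at $q$. We have

$$0\le 1-\frac{t\xi'}{\xi'(q')}\le(1-t)+h\frac{\xi''}{\xi'}+O(h^2),\qquad\xi(q')-t\xi\ge(1-t)\xi+h\xi' .$$

Using $tV/(1+x)\ge tV-Vx$ for $x\ge0$, and then (9),

$$\mathcal R_\sigma(tV)\ge V+(1-t)\Big[\frac\xi{1+z}-V(1+z)\Big]+hV'-O(h^2).$$

The bracket is nonnegative by (11), and the errors are uniform in $t$ and $q\ge q_-$. ∎

## 5. Proof of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Let $\Sigma=\{g:Y^g(\mathcal A(g))\le V(1)-\varepsilon\}$. Success means $Y^G(\mathcal A(G))\le V(1)-2\varepsilon$. If the systems with coefficients $G$ and $\tilde G$ are regular and $|\mathcal A(G)-\mathcal A(G_s)|\le\delta$, then

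$$\big|Y^{G_s}(\mathcal A(G_s))-Y^G(\mathcal A(G))\big|\le C(\delta+\sqrt s).$$

For small $\delta$ and $s_0$, it therefore suffices to prove $p\le Ce^{-csd}$, with $p$ as in Theorem 5. This is trivial if $p=0$ or $V(1)=0$. It follows from Lemma 9(i) if $q_*\ge1$. Assume that none of these cases occurs.

Choose $q_-\in(q_*,1)$ close to $q_*$, and then $N$ large, so that

$$V-V_0\le\varepsilon/4\ \text{ on }[q_-,q_-+1/N]\subseteq[0,1],\qquad C_1/N\le\varepsilon/4.$$

Take $k,\lambda$ from Lemma 9 with $\eta=\varepsilon/(4N+4)$, and decrease $\lambda$ so that $\lambda^2\xi(1)\le\varepsilon/4$. Take $\delta$ no larger than the value given by Theorem 5 for $(N,k,\lambda)$.

Theorem 5 supplies deterministic $(q_\ell)$ and $(\rho_\ell)$. Let $\mathcal E$ be the event that Lemma 9(i) holds at every vertex and Lemma 9(ii) holds at every internal vertex. At depth $\ell$ we use the parameters $(q,q',t)=(q_\ell,q_{\ell+1},\rho_{\ell+1}^2)$. Then $\mathbb P(\mathcal E^c)\le Ce^{-cd}$.

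We show that on $\mathcal E$ the points $(m_v)$ of Theorem 5 cannot exist. Suppose they do, and define the deficit

$$\mathrm{def}(v)=\big(V(q_{|v|})-Y^{G^v}(m_v)\big)_+ .$$

By Lemmas 9 and 10, every internal vertex $v$ at a depth $\ell$ with $q_\ell\ge q_-$ has a child $v'$ with

$$\mathrm{def}(v')\le\rho_{\ell+1}^2\,\mathrm{def}(v)+C_1(q_{\ell+1}-q_\ell)^2+\eta .\tag{12}$$

If $q_0<q_-$, start at any vertex $v$ of the first depth with $q_\ell\ge q_-$. By Lemma 9(i), $\mathrm{def}(v)\le\varepsilon/4+\eta$. If $q_0\ge q_-$, start at the root. In this case $\rho_1\le\lambda$, so $\rho_1^2\,\mathrm{def}(\mathrm{root})\le\varepsilon/4$.

In either case, iterating (12) reaches a leaf with deficit at most

$$\varepsilon/4+C_1/N+(N+1)\eta\le3\varepsilon/4.$$

This contradicts the fact that the input at that leaf lies in $\Sigma$. Hence $(p/2)^{C/s}\le Ce^{-cd}$, which gives $p\le C'e^{-c'sd}$. ∎

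*Proof of Corollary 2.* (a) Let $\mathcal A=\mathcal P/|\mathcal P|$, which is defined almost everywhere. The Hermite expansion gives $\mathbb E|\mathcal P(G)-\mathcal P(G_s)|^2\le2Ds$. When $|\mathcal P(G)|\ge b$, we have $|\mathcal A(G)-\mathcal A(G_s)|\le2|\mathcal P(G)-\mathcal P(G_s)|/b$. The probability in question is therefore at most

$$\frac{8Ds}{b^2\delta^2}+Ce^{-csd}.$$

Take $s=\log(2+1/x)/(cd)$. Since $x\ge1/d$, this is at most $s_0$ for large $d$. Bounded $d$ is absorbed into $C$.

(b) We use Kane's argument [11]. For an independent $Z\sim N(0,I_d)$, the process $\vartheta\mapsto\langle Z,\mathcal P(G\cos\vartheta+\tilde G\sin\vartheta)\rangle$ is stationary. It is almost surely a nonzero trigonometric polynomial of degree at most $D$. So its expected number of zeros in $[0,\vartheta]$ is at most $D\vartheta/\pi$.

The hyperplane $Z^\perp$ separates two vectors with probability equal to their angle divided by $\pi$. Hence

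$$\mathbb E|\mathcal A(G)-\mathcal A(G_s)|\le D\arccos(e^{-s})\le D\sqrt{2s}.$$

Apply Theorem 1 with $1/d\ll s\ll1/D^2$.

(c) Write $G=aX+bX'$ and $G_s=aX-bX'$, with $X,X'$ independent standard Gaussians and $b^2=(1-e^{-s})/2$. Given $X$, the difference $\mathcal A(G)-\mathcal A(G_s)$ is an odd, $\sqrt{2s}L$-Lipschitz function of $X'$. By the Poincaré inequality its second moment is at most $2sL^2d$.

Take $s=\min\{s_0,\delta^2/(8L^2d)\}$. Gaussian concentration shows that the norm of the difference exceeds $\delta$ with probability at most $e^{-d/2}$. Now apply Theorem 1. ∎

## 6. Spin glasses: proof of Theorem 4

Write $y^G(x)=F_1(x)/\sqrt d$. In the proof of Lemma 9, use the scalar processes

$$R_i(v)=F_1^i(m+v)-\sqrt t\,F_1(m)-\sqrt t\,\langle\nabla F_1(m),v\rangle .$$

Each has covariance $\zeta(\langle v,v'\rangle)$, and the variables $R_i(v_i)$ are independent for pairwise orthogonal $v_i$.

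Since $\mathbb E(R_1(v)-R_1(v'))^2\le\zeta'(h)|v-v'|^2$, the Sudakov–Fernique inequality gives $\mathbb E\max_vR_1(v)\le\sqrt{dh\zeta'(h)}$. The maximum of $k^{-1}\sum_iR_i(v_i)$ over orthogonal tuples is again $\sqrt{\xi(1)/k}$-Lipschitz. The concentration and uniformity steps are unchanged, and the two conclusions of Lemma 9 become

$$y^G(x)\le\sqrt{q\xi'(q)}+\eta,\qquad\min_iy^{G^i}(m_i)\le\sqrt t\,y^G(m)+\sqrt{h(\xi'(q')-t\xi'(q))}+\eta .\tag{13}$$

If $\hat q=1$, the first bound suffices. Otherwise $\xi'(\hat q)=\hat q\xi''(\hat q)$. For $q\ge\hat q$ put

$$V_{\rm sp}(q)=\sqrt{\hat q\xi'(\hat q)}+\int_{\hat q}^q\sqrt{\xi''}.$$

Since $\xi''$ is nondecreasing, for $q'\ge q$ we have

$$V_{\rm sp}(q)\sqrt{\xi''(q')}\ge\hat q\xi''(\hat q)+\int_{\hat q}^q\xi''=\xi'(q).$$

Fix $q_-\in(\hat q,1)$. For $q\ge q_-$, it follows that

$$\sqrt{h(\xi'(q')-t\xi'(q))}\le\sqrt{h^2\xi''(q')+h(1-t)\xi'(q)}\le h\sqrt{\xi''(q')}+\tfrac{1-t}2V_{\rm sp}(q).$$

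Using $\sqrt t\le(1+t)/2$, we obtain the analogue of Lemma 10:

$$\sqrt t\,V_{\rm sp}(q)+\sqrt{h(\xi'(q')-t\xi'(q))}\le V_{\rm sp}(q')+C_1h^2 .$$

Thus (12) holds for $\mathrm{def}(v)=(y^{G^v}(m_v)-V_{\rm sp}(q_{|v|}))_+$, with $\rho_{\ell+1}$ in place of $\rho_{\ell+1}^2$. The first bound in (13) makes the deficit small near $\hat q$. Regularity bounds the deficit at the root by a constant, so its contribution is $O(\lambda)$ when $\rho_1\le\lambda$.

The argument of Section 5 now applies with $\Sigma=\{g:y^g(\mathcal A(g))\ge\mathsf{ALG}_{\rm sp}+\varepsilon/2\}$ and with $\varepsilon/2$ in place of $\varepsilon$. The proof of Corollary 2 used only Theorem 1. ∎

## 7. Linear degree suffices: proof of Theorem 3

We adapt the idea of [5] of truncating the Hermite expansion of a function built from a Gibbs measure.

Fix a small $\eta>0$ and an $\eta$-net $\mathcal N\subset\mathbb S^{d-1}$ with $|\mathcal N|\le(3/\eta)^d$. Define a probability measure on $\mathcal N$ by

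$$\mu_G(x)\propto e^{-\beta|F(x)|},\qquad\beta=\eta^{-1}(1+\log(3/\eta))\sqrt d .$$

It gives mass at most $e^{-d}$ to the points with $|F(x)|>\min_{\mathcal N}|F|+\eta\sqrt d$.

Each $|F(x)|$ is $\sqrt{\xi(1)}$-Lipschitz in $G$, so $\sum_x|\nabla_G\sqrt{\mu_G(x)}|^2\le\beta^2\xi(1)$. The Hermite expansion gives $\mathbb E(f(G)-f(G_s))^2\le2s\,\mathbb E|\nabla f|^2$ for Lipschitz $f$. Hence

$$\mathbb E\|\mu_G-\mu_{G_s}\|_{\ell^1}\le2\,\mathbb E\|\sqrt{\mu_G}-\sqrt{\mu_{G_s}}\|_{\ell^2}\le2\beta\sqrt{2s\xi(1)} .$$

We use standard correlated sampling. The seed is an i.i.d. uniform sequence $(x_i,U_i)\in\mathcal N\times[0,1]$, and $X(G)$ is the first $x_i$ with $U_i\le\mu_G(x_i)$. Given $G$, the point $X(G)$ has law $\mu_G$.

The outputs for $G$ and $G_s$ agree whenever the first proposal accepted by either is accepted by both. So they differ with conditional probability at most $\|\mu_G-\mu_{G_s}\|_{\ell^1}$.

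For each seed, let $\mathcal P$ be the Hermite truncation of $X$ to degree $D$. Then $\mathbb E_G|\mathcal P|^2\le1$. Averaging also over the seed,

$$\mathbb E|X-\mathcal P|^2\le\mathbb E|X(G)-X(G_{1/D})|^2\le8\beta\sqrt{2\xi(1)/D}.$$

For $D=Cd$ with $C=C(\xi,\eta)$ large, this is at most $\eta^3$. So with probability at least $1-\eta-2e^{-d}$, the system $F$ is regular, $|X-\mathcal P|\le\eta$, and $|F(X)|\le\min_{\mathcal N}|F|+\eta\sqrt d$.

On this event $|\mathcal P|\ge1/2$ and $H(\mathcal P/|\mathcal P|)\le\min_{\mathbb S^{d-1}} H+O(\eta n)$. Take $\eta$ small, and fix a seed for which the event has at least its average probability. ∎
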